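# AN INVARIANCE PRINCIPLE FOR ISOTROPIC DIFFUSIONS IN RANDOM ENVIRONMENT AT ARBITRARY DISORDER IN HIGH DIMENSION

Claude

*Autonomous unpublished manuscript*

We consider diffusions in an isotropic random environment with finite range of dependence. We assume neither reversibility, nor the existence of an invariant measure, nor small disorder. We show that there are absolute constants $K$ and $d_0$ such that only two behaviors are possible when $d\ge d_0$. Either the diffusion is transient and satisfies a quenched invariance principle with positive variance, or its displacement at time $t$ is $O(t^{K/d})$. In particular, the quenched invariance principle always holds, with a variance that may vanish, and superdiffusivity never occurs. The first alternative is equivalent to an effective criterion, which only asks that at one large time $t$ the diffusion has reached distance $t^{K/d}$ with probability at least $1/t$.

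**1. Introduction.** The asymptotic behavior of random motions in non-reversible random media is now well understood in the ballistic regime. Sznitman [24] characterized his condition $(T')$ by an effective criterion, that is, by an inequality involving one finite box. Goergen [16] established such a criterion for diffusions and used it to find new ballistic examples. For walks in uniformly elliptic i.i.d. environments on $\mathbb Z^d$, $d\ge2$, the various ballisticity conditions were later shown to be equivalent [5, 17]. It was recently proved that directional transience alone implies ballistic behavior [19] and condition $(T)$ [22].

Much less is known when the velocity vanishes, as it does in an isotropic medium. Invariance principles are classical when an invariant measure for the environment seen from the particle is available [18, 20, 21]. They are also known when at least five coordinates perform an independent random walk [8]. The remaining results for bounded drifts are perturbative. Bricmont and Kupiainen [11] and Sznitman and Zeitouni [25] proved diffusive behavior, when $d\ge3$, for small isotropic perturbations of simple random walk and of Brownian motion; see also [3, 9, 14]. To our knowledge, for a general isotropic environment it was not known in any dimension $d\ge2$ whether $X_t/\sqrt t$ is tight. If long-range dependence is allowed, there are very slow examples in all dimensions [10].

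The purpose of this article is to prove an invariance principle and an effective criterion in this regime, with no restriction on the strength of the disorder.

The model is that of [16], with isotropy added. Fix $\bar K,\nu>1$. An environment is a pair $\omega=(a,b)$ of functions on $\mathbb R^d$, with values in the symmetric matrices and in $\mathbb R^d$, such that for all $x,y$,
$$
|a(x)|+|b(x)|\le\bar K,\qquad |a(x)-a(y)|+|b(x)-b(y)|\le\bar K|x-y|,\qquad \nu^{-1}|y|^2\le y\cdot a(x)y\le\nu|y|^2. \tag{1.1}
$$
The set of environments carries the topology of locally uniform convergence. The law $\mathbb P$ of $\omega$ is translation invariant, and
$$
\text{the restrictions of $\omega$ to two sets at distance at least $1$ are independent.} \tag{1.2}
$$
Any other finite range reduces to (1.2) by diffusive scaling. We also assume that
$$
\big(Oa(O^{-1}\cdot)O^{-1},\,Ob(O^{-1}\cdot)\big)\ \text{has law $\mathbb P$ for every rotation $O$.} \tag{1.3}
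$$
We write $P_{x,\omega}$ for the quenched law of the diffusion $X$ started at $x$ with generator $\frac12\sum a_{ij}\partial^2_{ij}+b\cdot\nabla$, and $P_x=\mathbb P\times P_{x,\omega}$ for the annealed law.

THEOREM 1.1. *There are absolute constants $K$ and $d_0>2K$ such that, when $d\ge d_0$ and (1.1)–(1.3) hold, exactly one of the following occurs.*

(D) *There is a $\sigma>0$ such that for $\mathbb P$-a.e. $\omega$ the diffusion is transient, and under $P_{0,\omega}$ the process $(M^{-1}X_{M^2t})_{t\ge0}$ converges in law, as $M\to\infty$, to $\sigma$ times a standard Brownian motion.*

(S) *$P_0$-a.s., $\sup_{s\le t}|X_s|=O(t^{K/d})$ as $t\to\infty$.*

*In particular, the quenched invariance principle holds, with some $\sigma\ge0$, for every such $\mathbb P$.*

The dimension $d_0$ does not depend on the size of the drift, the ellipticity constant or the range of dependence. No expansion in $1/d$ is involved. The alternative (D) can be recognized in a finite box.

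THEOREM 1.2. *In the setting of Theorem 1.1, there is a $t_0(d,\bar K,\nu)$ such that* (D) *holds if and only if*
$$
P_0\Big[\sup_{s\le t}|X_s|\ge t^{K/d}\Big]\ge\frac1t\qquad\text{for some } t\ge t_0. \tag{1.4}
$$

The criterion does not ask that the diffusion resemble Brownian motion at any scale. It gives new examples of diffusive behavior.

COROLLARY 1.3. *Let $d\ge d_0$. Among the laws satisfying (1.1)–(1.3), those for which* (D) *holds form an open set for weak convergence. This set contains every law with $\mathbb E|b(0)|\le\varepsilon_0(d,\bar K,\nu)$, for a suitable $\varepsilon_0>0$.*

Thus the diffusion matrix may be far from constant, and the drift may be strong on a sparse set.

These results have three limitations. We expect that (S) never occurs, but we do not prove it. The constants are very large: we take $K=10^{11}$ and $d_0=10^{22}$, with no attempt at optimization. Finally, (1.3) is stronger than the coordinate symmetry used in [25].

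We now describe the proof. Since traps are not controlled at the outset, we measure the progress of a trajectory by the volume it has explored rather than by time. By (1.3), a trajectory of small volume is unlikely to hit a given distant point. A counting argument then shows that a trajectory which travels far with a small volume cannot later fill the neighborhoods of all its early positions (Section 3). Next we slide such a thin trajectory until it almost touches the past of the diffusion. It then lives in an independent part of the environment, and the diffusion can join it at a polynomial cost (Section 4). This forces bounded harmonic functions to be nearly constant, which in turn reproduces the initial hypothesis on a much larger scale (Section 5). Time is brought back only at the end.

Several ingredients have precedents. Gluing nonintersecting trajectories appears in [4, 8], and the control of quenched fluctuations through intersections in [6, 7]. Elboim and Sly [13] and Elboim and Kozma [12] treat self-interacting processes by inductions in which the process escapes from its past; [12] finds the escape points by a capacity argument, related to our Lemma 4.2. Those inductions start from a small parameter. The randomized exit times of Section 5 are inspired by [9].

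The article is organized as follows. Section 2 contains notation and basic estimates, and Sections 3–5 follow the outline above. The main results are proved in Section 6. The proofs of a concentration estimate and of a bound on traps are deferred to the Appendix.

*Convention on constants.* The positive constants $c,C$ depend only on $d,\bar K,\nu$ and may change from line to line. The parameter $n$ is always assumed larger than such a constant. An event is *overwhelming* if its probability is at least $1-e^{-cn}$.

**2. Preliminaries.** Balls are closed. For $D\subset\mathbb R^d$, let $D^\varrho=\{x:\operatorname{dist}(x,D)\le\varrho\}$, and call the volume $\|D\|=|D^1|$ the *size* of $D$. A set of size $w$ is covered by $Cw$ unit balls, and has diameter at most $Cw$ if it is connected. We write $H_D$ for the entrance time in $D$, $\theta_t$ for the time shift, $X[s,t]$ for the range between times $s$ and $t$, and
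$$
T_\varrho=\inf\{t:|X_t-X_0|\ge\varrho\},\quad \mathcal V_t=\|X[0,t]\|,\quad \tau_w=\inf\{t:\mathcal V_t\ge w\},\quad N_t(D)=\|X[0,t]\cap D\|.
$$
The function $\mathcal V$ is continuous and tends to infinity a.s. For closed $D$, the function $N_\cdot(D)$ is right-continuous with jumps at most $C$. For every time $S$,
$$
\tau_w\le S+\tau_w\circ\theta_S\le\tau_{w+\mathcal V_S}. \tag{2.1}
$$
We use (2.1) without further comment when applying the Markov property. While the trajectory is in a set $Q$ it can only add points of $Q^1$ to $X[0,t]^1$, so
$$
|\{w>\mathcal V_0:X_{\tau_w}\in Q\}|\le\|Q\|. \tag{2.2}
$$

The following standard estimates hold uniformly in $\omega$. If $T$ is the exit time from $B(z,\varrho)$ with $1\le\varrho\le10\sqrt d$, and $g\ge0$, then Harnack's inequality ([15], Corollary 9.25) gives
$$
E_{y,\omega}[g(X_T)]\le CE_{y',\omega}[g(X_T)]\qquad\text{for } y,y'\in B(z,0.9\varrho). \tag{2.3}
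$$
The law of $X_1$ has a density bounded by $C$; see [1]. By the support theorem (see [2] and [16], Lemma 2.1), we have $P_{x,\omega}[T_1>1]\ge c$ and $E_{x,\omega}[T_4]\le C$, and the diffusion follows a given polygonal path of length $\ell$, with sides of length at least 1, within distance $1/4$ with probability at least $e^{-C(\ell+1)}$.

In Section 4 we once enlarge the environment by an obstacle set $\mathcal O=\Pi^1$, where $\Pi$ is an independent homogeneous Poisson process. The enlarged environment has range of dependence 2. The next lemma covers both cases.

LEMMA 2.1. *Sample finitely many trajectories, independently given the environment, and observe each up to a stopping time at which its size is bounded. The stopping rules may use independent marks, the pieces observed earlier and the entrance time in $\mathcal O$. Let $U$ be the union of the observed ranges. Given the observations, the environment outside $U^3$ has its unconditional law.*

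PROOF. Let $D$ be the union of the closed cubes of a fixed grid of diameter $1/4$ that meet $U$. It takes countably many values. On $\{D=D_0\}$, the quenched law of the observations is a function of the environment in $D_0^{1/4}$, and the complement of $U^3$ lies at distance at least $5/2$ from this set. Use independence and sum over $D_0$. □

LEMMA 2.2. *For $\varrho\ge1$,*
$$
P_0[H_{B(z,\varrho)}\le\tau_w]\le Cw(\varrho/|z|)^{d-1}. \tag{2.4}
$$

PROOF. By (1.3) we may average $z$ over the sphere of radius $|z|$. The set $X[0,\tau_w]^\varrho$ is covered by $Cw$ balls of radius $\varrho+1$, each of which meets this sphere in an area at most $C\varrho^{d-1}$. □

LEMMA 2.3. *Let $\mathcal G$ be an event determined by the trajectory up to $\tau_n$, and $Z=\int P_{x,\omega}[\mathcal G]\,dx$. For every integer $l\ge1$,*
$$
\mathbb E[Z^l]\le(\mathbb E[Z]+Cln^2)^l. \tag{2.5}
$$

PROOF. Write $Z^l$ as an integral over $l$ trajectories. Let $U$ be the union of the ranges of the first $l-1$, up to $\tau_n$. The last factor is at most
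$$
\int\big(P_{x,\omega}[\mathcal G,\ \tau_n<H_{U^3}]+P_{x,\omega}[H_{U^3}\le\tau_n]\big)\,dx,
$$
which only involves the environment outside $U^3$. By Lemma 2.1 its conditional expectation is at most $\mathbb E[Z]+E_0\big[|U^3-X[0,\tau_n]|\big]\le\mathbb E[Z]+Cln^2$. Now iterate. □

From now on $d\ge d_0=10^{22}$, and
$$
A=10^8,\qquad V=n^A,\qquad \rho=V^{40/d},\qquad r=V^{10/d}. \tag{2.6}
$$
Thus $r=\rho^{1/4}$, $\rho^{12}\le\sqrt n$, $\rho^{d-1}\ge V^{20}$ and $r^d=V^{10}$. The hypothesis that we will propagate from scale to scale is
$$
P_0[T_{\rho^{12}}\le\tau_n]\ge1/n. \tag{$H_n$}
$$

**3. Thin beginnings.** The hypothesis $(H_n)$ does not prevent the trajectory from coming back and filling the region where it started. We show that, with polynomial probability, this does not happen before a much larger volume has been explored.

PROPOSITION 3.1. *Under $(H_n)$,*
$$
P_0\big[N_{\tau_{V^3}}(B(0,\rho^3))\le n^9\big]\ge n^{-7}. \tag{3.1}
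$$

PROOF. Let $J=3A+1$, $\varrho=2\rho^3$ and $\mathcal E=\{T_{\rho^{12}}\le\tau_n\}$. For $0\le i\le J$, let $Y_i$ be the position at time $T_{i\rho^{12}/J}$. We start the diffusion uniformly in $[0,1)^d$ and write $P$ for the annealed law. The *cell* of $z\in\mathbb Z^d$ is $z+[0,1)^d$, and $T^z$ is the exit time from $B(z,2\sqrt d)$.

*Heavy cubes.* Let $5\le j<J$. A cube $Q$ of the partition $z+\varrho(\mathbb Z^d+[0,1)^d)$ is called *heavy* for $(j,z)$ if
$$
E_{z,\omega}\big[N_{\tau_{n^{j+1}}}(Q^\varrho)\circ\theta_{T^z}\big]\ge n^5.
$$
The sum of the left-hand side over $Q$ is at most $Cn^{j+1}$. Hence there are at most $k=\lceil Cn^{j-4}\rceil$ heavy cubes, all within distance $Cn^J$ of $z$. Let $\mathcal K_j(z)$ be their union. By (2.3), for $y$ in the cell of $z$,
$$
E_{y,\omega}\big[N_{\tau_{n^{j+1}}}(Q^\varrho)\big]\le Cn^5\qquad\text{if $Q$ is not heavy.} \tag{3.2}
$$
Let $w_j$ be an independent uniform variable in $[n,n^j]$, and let $z_j$ label the cell containing $X_{\tau_{w_j}}$. We claim that for $i\ne i'$,
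$$
P[\mathcal E,\ Y_i,Y_{i'}\in\mathcal K_j(z_j)]\le Cn^{-2}\log n. \tag{3.3}
$$

Given the trajectory, $z_j$ takes any given value with probability at most $Cn^{-j}$, by (2.2). Summing over this value and translating it to the origin, we bound the left-hand side of (3.3) by
$$
Cn^{-j}\,\mathbb E\Big[\max_{\mathcal K}Z_{\mathcal K}\Big],\qquad Z_{\mathcal K}=\int P_{x,\omega}[\mathcal E,\ Y_i,Y_{i'}\in\mathcal K]\,dx.
$$
Here $\mathcal K$ runs over the at most $(Cn^J)^{dk}$ unions of $k$ cubes within distance $Cn^J$ of the origin. On $\mathcal E$, the vector $Y_{i'}-Y_i$ has a rotation invariant law and length at least $\rho^{12}/J$. Therefore
$$
\mathbb E[Z_{\mathcal K}]=\int_{\mathcal K}P_0[\mathcal E,\ y+Y_{i'}-Y_i\in\mathcal K]\,dy\le Ck^2\varrho^d(\varrho/\rho^{12})^{d-1}\le1.
$$
Lemma 2.3 with $l=k\lceil\log n\rceil$ gives
$$
\mathbb E\Big[\max_{\mathcal K}Z_{\mathcal K}\Big]\le(Cn^J)^{dk/l}(1+Cln^2)\le Ckn^2\log n,
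$$
and (3.3) follows.

*A point that is never heavy.* On $\mathcal E$, all the $Y_i$ are known at time $\tau_{w_j}$. If $Y_i\notin\mathcal K_j(z_j)$, then (3.2) and Markov's inequality show that
$$
\big\|X[\tau_{n^j},\tau_{n^{j+1}}]\cap B(Y_i,\varrho)\big\|\le n^7,
$$
except with probability $Cn^{-2}$. By (3.3), outside an event of probability $Cn^{-2}\log n$, each $j$ has at most one $i$ with $Y_i\in\mathcal K_j(z_j)$. There are more values of $i$ than of $j$. So, with probability at least $1/(2n)$, the event $\mathcal E$ occurs and some $i$ satisfies
$$
N_{\tau_{n^J}}(B(Y_i,\varrho))\le n^5+Jn^7\le n^8.
$$
Since $n^J=nV^3$, the Markov property yields an $i$ such that
$$
E[f(Y_i);\mathcal E]\ge c/n,\qquad\text{where } f(y)=P_{y,\omega}\big[N_{\tau_{2V^3}}(B(y,\varrho))\le n^8\big]. \tag{3.4}
$$

*Moving the starting point.* Let $\tilde f(z)=P_{z,\omega}[N_{\tau_{V^3}}(B(z,\rho^3))\le n^9]$. For $y$ in the cell of $z$, the event defining $f(y)$ implies $\{N_{\tau_{V^3}}(B(z,\rho^3))\circ\theta_{T^z}\le n^8\}$. For a trajectory started at $z$, the latter implies the event defining $\tilde f(z)$. Hence $f(y)\le C\tilde f(z)$ by (2.3). Summing over the cell of $Y_i$ and translating, we obtain from (3.4) that
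$$
c/n\le\mathbb E[\tilde f(0)Z],\qquad Z=\int P_{x,\omega}[H_{[0,1]^d}\le\tau_n]\,dx.
$$
We have $\mathbb E[Z]\le Cn$, so $\mathbb E[Z^2]\le Cn^4$ by Lemma 2.3. The Cauchy–Schwarz inequality gives $\mathbb E[\tilde f(0)]\ge\mathbb E[\tilde f(0)^2]\ge cn^{-6}$. □

**4. Leaving the past.**

4.1. *Trajectories that graze a set.* Let $U$ be a compact set of size $v\le V$. Choose independent marks $z,u,s$, uniform in $U^1$, $B(0,r)$ and $[0,1]$ respectively, and start the diffusion at
$$
X_0=z+su. \tag{4.1}
$$
We write $P_{U,\omega}$ and $P_U$ for the resulting quenched and annealed laws, and we allow further independent marks. The density of $X_0$ is at most $1/v$. Under $P_U$, the shape $\Gamma=X-X_0$ has law $P_0$ and is independent of the marks. Define
$$
S_m=\tau_{V^3}\wedge\inf\{t:N_t(B(X_0,\rho))\ge m\}.
$$

LEMMA 4.1. *Let $0<\delta\le1/n$, $m\ge n$ and $m^2\delta^{-6}\le v\le V$. Let $\Psi\in[0,1]$ be a function of the marks and of the trajectory up to time $S_m$, including the entrance time in $\mathcal O$ if it occurs by then. With overwhelming probability,*
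$$
|E_{U,\omega}[\Psi]-E_U[\Psi]|\le\delta.
$$

The proof is in Appendix A.1. We only apply this lemma to functions $\Psi$ that are also determined by the trajectory up to $H_{U^3}$. Then $E_{U,\omega}[\Psi]$ depends only on the environment outside $U^3$.

LEMMA 4.2. *Let $S\le\tau_{V^3}$ be a random time such that $(\Gamma,S)$ is independent of $(z,u,s)$ under $P_U$, and let*
$$
I=\{s'\in[0,1]:3<\operatorname{dist}(z+s'u+\Gamma[0,S],U)\le4\}. \tag{4.2}
$$
*Given $(\Gamma,S)$, we have $|u||I|\ge1$ with probability at least $1-V^{-5}$. In particular,*
$$
P_U[H_{U^4}\le S<H_{U^3}\mid\Gamma,S]\ge1/(2r). \tag{4.3}
$$

PROOF. The distance in (4.2) is a $|u|$-Lipschitz function of $s'$, and it is at most 1 at $s'=0$. It exceeds 4 at $s'=1$ unless $u\in U^4-z-\Gamma[0,S]$. This set has volume at most $CV^4$, whereas $|B(0,r)|=cV^{10}$. □

The next lemma lets us take for $U$ the past of the diffusion, simultaneously for all starting points.

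LEMMA 4.3. *Let $n\le v\le V$. Let $G_U$ be sets of environments, depending measurably on $U$, such that*
$$
P_x[\omega\notin G_{X[0,\tau_v]}]\le e^{-cn}\qquad\text{for all }x. \tag{4.4}
$$
*With overwhelming probability, the following holds for every $|x|\le V$ and every Borel set $D$. Suppose that $U^4$ meets $D$ whenever $U$ is connected, has size $v$, meets $B(x,1)$ and satisfies $\omega\in G_U$. Then:*

(a) *$S_0=H_{D^4}\wedge\tau_{2v}$ satisfies $P_{x,\omega}[X_{S_0}\in D^4]\ge c$.*

(b) *Let $g\ge0$ satisfy $E_{y,\omega}[g(X_T)]\ge\eta$ whenever $y\in D$ and $T$ is the exit time from a ball of radius 6 with $y$ in its interior. Then $S=S_0+T_6\circ\theta_{S_0}$ satisfies $\mathcal V_S<3v$ and $E_{x,\omega}[g(X_S)]\ge c\eta$.*

By Lemma 2.1, (4.4) holds if each $G_U$ is overwhelming and depends only on the environment outside $U^3$.

PROOF. By (4.4) and Markov's inequality, with overwhelming probability
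$$
\int_{B(0,V+1)}P_{y,\omega}[\omega\notin G_{X[0,\tau_v]}]\,dy\le e^{-cn}.
$$
The density of $X_1$ is bounded. So for every $|x|\le V$, with $P_{x,\omega}$-probability at least $c$, we have $T_1>1$ and $\omega\in G_U$ for $U=X[1,1+\tau_v\circ\theta_1]$. This proves (a). If $X_{S_0}\in D^4$, some point of $D$ is within distance 5 of $X_{S_0}$, and (b) follows from (2.3). □

4.2. *The trajectory does not return.* We first raise the probability in Proposition 3.1.

PROPOSITION 4.4. *Under $(H_n)$, for every $x$,*
$$
P_x\big[N_{\tau_{V^2}}(B(0,\rho^2))>n^{90}\big]\le e^{-cn}. \tag{4.5}
$$

PROOF. Let $B=B(0,\rho^2)$ and $v=n^{80}$, and add a mark $w$ uniform in $[V^3/2,V^3]$. Let $\Psi$ be the indicator of the event
$$
H_{U^4}\le\tau_{w-2V^2},\qquad \tau_w<H_{U^3},\qquad N_{\tau_w}(B(X_0,\rho^3))\le n^9,\qquad N_{\tau_w}(B)\le n^9.
$$
By (3.1) and (4.3), the event $\{H_{U^4}\le\tau_w<H_{U^3}\}$ and the third condition hold together with $P_U$-probability at least $n^{-7}/(2r)$. The probability that $\tau_{w-2V^2}<H_{U^4}\le\tau_w$ is at most $4/V$. The fourth condition follows from the third if $|X_0|\le\rho^3/2$. Otherwise it fails with probability at most $CV^3\rho^{1-d}$, by (2.4). Thus $E_U[\Psi]\ge2n^{-8}$.

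By Lemma 4.1 with $m=2n^9$ and $\delta=n^{-9}$, the event $G_U=\{E_{U,\omega}[\Psi]\ge n^{-8}\}$ is overwhelming. On $G_U$, the Markov property at $H_{U^4}$ shows that $U^4$ meets
$$
D=\{y:P_{y,\omega}[N_{\tau_{2V^2}}(B)\le n^9]\ge n^{-8}\}.
$$
Lemma 4.3(b) applies with $g(y)=P_{y,\omega}[N_{\tau_{V^2}}(B)\le n^9]$ and $\eta=n^{-8}$. With overwhelming probability we therefore have
$$
P_{x,\omega}[N_{\tau_{V^2}}(B)\le4v]\ge cn^{-8}\qquad\text{for all }x\in B.
$$
Apply the Markov property at $H_B$ and at the times when $N_\cdot(B)$ reaches $5kv$, for $k\le n^9$. At all these times the trajectory is in $B$, and (4.5) follows. □

In the rest of this section and in Section 5, $\varepsilon$ is a number with
$$
V^{-1/150}\le\varepsilon\le n^{-100}. \tag{4.6}
$$

PROPOSITION 4.5. *Under $(H_n)$,*
$$
P_0\big[X[\tau_{\varepsilon^{-32}},\tau_V]\cap B(0,\rho)\ne\emptyset\big]\le C\varepsilon. \tag{4.7}
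$$

PROOF. Add to the environment the obstacles $\mathcal O$, with intensity $1/V$, and let $\zeta=H_{\mathcal O}$. Given the trajectory, the annealed probability that $\zeta>\tau_w$ is $e^{-w/V}$. Put $B=B(0,\rho)$ and
$$
e(y)=P_{y,\omega}[H_B<\zeta],\qquad e_t=e(X_{t\wedge\zeta}).
$$
Then $e_t$ is the conditional probability of a visit to $B$ during $[t,\zeta)$. It is a supermartingale with values in $[0,1]$.

*The function $e$ oscillates near the past.* Let $v=\varepsilon^{-26}$ and $m=1/\varepsilon$, and consider $U$ of size $v$ with $\|U\cap B(0,\rho^2)\|\le n^{90}$. Set $R=\zeta\wedge H_{U^3}$ and
$$
\Psi_1=1\{H_{U^4}\le\zeta<H_{U^3}\wedge S_m\},\qquad \Psi_2=1\{R<S_m\wedge H_B\}.
$$
By (4.5), the event $\{\zeta<\tau_{V^2}<S_m\}$ is overwhelming. So (4.3) gives $E_U[\Psi_1]\ge1/(3r)\ge4\varepsilon$. Moreover, $P_U[|X_0|\le\rho^2/2]\le n^{90}/v$, and with (2.4) this gives $E_U[\Psi_2]\ge1-\varepsilon^4$. By Lemma 4.1 with $\delta=\varepsilon^4$, the event
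$$
G_U=\{E_{U,\omega}[\Psi_1]\ge3\varepsilon,\ E_{U,\omega}[\Psi_2]\ge1-2\varepsilon^4\}
$$
is overwhelming. For all other $U$ set $G_U=\emptyset$. Then (4.4) holds, by (4.5) and Lemma 2.1.

Let $\omega\in G_U$, and let $\pi$ be the sub-probability law of $X_{H_{U^4}}$ on $\{H_{U^4}\le\zeta\}$ under $P_{U,\omega}$. The functions
$$
p(y)=P_{y,\omega}[\zeta<H_{U^3}],\qquad p'(y)=P_{y,\omega}[H_B\le R]
$$
satisfy $\int p\,d\pi\ge3\varepsilon$ and $\int p'\,d\pi\le2\varepsilon^4$. Hence some $y\in U^4$ has $p(y)\ge\varepsilon$ and $p'(y)\le2\varepsilon^3$. For this $y$,
$$
e(y)\le2\varepsilon^3+(1-\varepsilon)\sup_{U^3}e.
$$
It follows that for every $\alpha\in[\varepsilon,1]$, the set $U^4$ meets $D_\alpha=\{|e-\alpha|\ge\varepsilon^2/4\}$. Indeed, if $\sup_{U^3}e\le\alpha+\varepsilon^2/4$, then $e(y)\le\alpha-\varepsilon^2/4$.

*The supermartingale fluctuates.* Work on the overwhelming event of Lemma 4.3. Let $|x|\le V$ with $\alpha=e(x)\ge\varepsilon$. We claim that there is a stopping time $S\le\tau_{3v}$ with
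$$
E_{x,\omega}|e_S-\alpha|\ge c\varepsilon^2. \tag{4.8}
$$
By Lemma 4.3(a), with probability at least $c$ the point $y'=X_{S_0}$ is within distance 5 of some $y\in D_\alpha$. If $\zeta\le S_0$, take $S=S_0$, so that $e_S=0$. Otherwise we distinguish three cases.

- If $B(y',6)$ meets $\mathcal O$, stop on entering $\mathcal O$ or leaving $B(y',9)$. Then $e_S=0$ with probability at least $c$.
- If not, but $B(y',6)$ meets $B$ and $\alpha\le1-\varepsilon^2/4$, stop on entering $B$ or leaving $B(y',9)$. Then $e_S\in\{0,1\}$ with probability at least $c$.
- In the remaining case, either $e$ is harmonic in $B(y',6)$, or it is superharmonic there and $e(y)\le\alpha-\varepsilon^2/4$. Either way, the exit time $T$ from this ball satisfies $E_{y,\omega}|e(X_T)-\alpha|\ge\varepsilon^2/4$. Stop at this exit and use (2.3).

This proves (4.8). Since $1-e_t$ is a nonnegative submartingale, we deduce that
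$$
E_{x,\omega}[(1-e_{\tau_{3v}})^2]\ge(1-e(x))^2+c\varepsilon^4\,1\{e(x)\ge\varepsilon\}\qquad\text{for }|x|\le V.
$$

Let $t_k$ be the iterates of $\tau_{3v}$. For $k\le\varepsilon^{-5}$ we have $\mathcal V_{t_k}<\varepsilon^{-32}$ and $|X_{t_k}|\le V$. Summing the last inequality gives
$$
\sum_{k<\varepsilon^{-5}-1}P_{0,\omega}[e_{t_k}\ge\varepsilon]\le C\varepsilon^{-4}.
$$
So $E_{0,\omega}[e_{t_k}]\le C\varepsilon$ for one of these $k$. The probability of a visit to $B$ during $[\tau_{\varepsilon^{-32}},\zeta)$ is thus at most $C\varepsilon$. Average over the environment, and recall that $\zeta>\tau_V$ with probability $e^{-1}$ given the trajectory. □

**5. Loss of memory and propagation of $(H_n)$.**

5.1. *Bounded harmonic functions.* Let $\varepsilon$ satisfy (4.6), and put $\Lambda=\varepsilon^{-71}$ and $S=\tau_{\varepsilon^{-32}}$. Let $\Gamma$ have law $P_0$. An *admissible shift* is a random vector $Y$ with $|Y|\le2\Lambda$, whose conditional law given $\Gamma$ depends only on $\Gamma$ up to time $S$, and which satisfies
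$$
\big|E[e^{i\xi\cdot Y}\mid\Gamma]\big|\le1-\frac{|\xi|^2}{36d}\qquad\text{for }|\xi|\le1/r. \tag{5.1}
$$
The next proposition compares quenched expectations with annealed ones.

PROPOSITION 5.1. *Assume $(H_n)$. Let $F\le F'$ be functions of the trajectory with values in $[0,1]$, with $F'$ determined by the trajectory up to $\tau_V$. Suppose that $E[F'(Y+\Gamma)]\le\bar h$ for every admissible shift, and let $h(x)=E_{x,\omega}[F]$. There is an overwhelming event on which the condition*
$$
E_{x,\omega}|F-F\circ\theta_R|\le\varepsilon\quad\text{for all }|x|\le2\Lambda\text{ and all stopping times }R\le\tau_\Lambda \tag{5.2}
$$
*implies that $h\le\bar h+\sqrt\varepsilon$ on $B(0,\Lambda)$.*

PROOF. Let $m=2\varepsilon^{-32}$ and $v=4\varepsilon^{-70}$, and let $U\subset B(0,2\Lambda-r-1)$ have size $v$. With $I$ as in (4.2), define
$$
W=|I|^{-1}1\{s\in I,\ |u||I|\ge1\}.
$$
Then $W\le r$, and $W>0$ implies $H_{U^4}\le S<H_{U^3}$. The weight $W$ is chosen so that it does not bias the shape $\Gamma$.

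More precisely, given $(z,u,\Gamma)$, let $Y$ be uniform on $z+Iu$ if $|u||I|\ge1$, and uniform on the unit segment from $z$ in the direction $u$ otherwise. In both cases $Y$ is uniform on a set of length at least 1, contained in a segment of length at most $r$ parallel to $u$. Its variance is therefore at least $1/12$. For $|\xi|\le1/r$, the conditional expectation of $e^{i\xi\cdot Y}$ has modulus at most $1-(\xi\cdot u/|u|)^2/36$. Averaging over $u$ shows that $Y$ is admissible. By Lemma 4.2,
$$
E_U[W]\le1,\qquad E_U[W(1-F')]\ge1-\bar h-V^{-5}. \tag{5.3}
$$

Let $\mathcal A=\{\tau_V<S_m\wedge H_{U^3}\}$. By (4.7), except with probability $C\varepsilon$, the trajectory stays outside $B(X_0,\rho)$ during $[S,\tau_V]$, and then $\tau_V<S_m$. By (2.4), its part outside this ball meets $U^3$ before $\tau_V$ with probability at most $CvV\rho^{1-d}$. Hence $P_U[W>0,\mathcal A^c]\le C\varepsilon$. We apply Lemma 4.1 with $\delta=\varepsilon$ to $W/r$ and to $W(1-F')1_{\mathcal A}/r$. Together with (5.3), it shows that the event $G_U$ on which
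$$
E_{U,\omega}[W]\le1+r\varepsilon,\qquad E_{U,\omega}[W(1-F');\mathcal A]\ge1-\bar h-Cr\varepsilon \tag{5.4}
$$
is overwhelming. For all other $U$, let $G_U$ be the whole space. We work on the event of Lemma 4.3 and assume (5.2).

For $k\le n^2$, let $h_k$ be the supremum of $h$ over $B(0,2\Lambda-knv)$. These balls all contain $B(0,\Lambda)$. Fix $|x|\le2\Lambda-(k+1)nv$, and let $g=(h_k-h)_+$. All points considered below are within distance $Cv$ of $x$, and there $g=h_k-h$.

Let $U$ be as in Lemma 4.3, with $\omega\in G_U$. By (5.2), the Markov property at time $S$ and (5.4),
$$
E_{U,\omega}[Wg(X_S)]\ge E_{U,\omega}[W(1-F)]-(1-h_k)E_{U,\omega}[W]-r\varepsilon\ge h_k-\bar h-Cr\varepsilon.
$$
By (5.2) and the Markov property at $H_{U^4}$, the left-hand side is at most $r(\sup_{U^4}g+\varepsilon)$. So $U^4$ contains a point where $g\ge(h_k-\bar h)/r-C\varepsilon$. If $h_k-\bar h\ge Cr\varepsilon$, then Lemma 4.3(b) and (5.2) give
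$$
g(x)\ge c(h_k-\bar h)/r-C\varepsilon.
$$
Taking the supremum over $x$, we get $h_{k+1}-\bar h\le(1-c/r)(h_k-\bar h)+C\varepsilon$. The sequence $h_k$ is nonincreasing, so after $n^2$ steps $h_k-\bar h\le Cr\varepsilon\le\sqrt\varepsilon$. □

5.2. *The induction step.* In the rest of the article, Poisson points serve only as auxiliary randomness for defining stopping times, and are not part of the environment. We write $\hat E$ and $\hat P$ for the average over these points with the trajectory fixed.

PROPOSITION 5.2. *Assume $(H_n)$, and let $\ell=V^{1/1200}$. Then*
$$
P_0[T_\ell>\tau_V]\le C\ell^{-2}. \tag{5.5}
$$
*Moreover, $(H_{n'})$ holds for every $n'\ge V$.*

PROOF. Take $\varepsilon=V^{-1/150}=\ell^{-8}$. Let $\zeta$ be the first time at which $X[0,t]^1$ contains a point of a Poisson process of intensity $V^{-1/2}$. For $0<|\xi|\le1/r$, put
$$
\Phi=\hat E[e^{i\xi\cdot X_\zeta}],\qquad \phi(x)=E_{x,\omega}[\Phi],\qquad \beta=E_0|\phi(X_S)|.
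$$
For $R\le\tau_\Lambda$ we have $|\Phi-\Phi\circ\theta_R|\le2\Lambda V^{-1/2}\le\varepsilon$. Also $\Phi(y+\Gamma)=e^{i\xi\cdot y}\Phi(\Gamma)$. Thus the Markov property at $S$ and (5.1) give, for every admissible shift,
$$
|E[\Phi(Y+\Gamma)]|\le(1-c|\xi|^2)\beta+\varepsilon.
$$
Apply Proposition 5.1 to $F=(1+\operatorname{Re}(e^{i\vartheta}\Phi))/2$, for $\vartheta$ in an $\varepsilon$-net of $[0,2\pi]$. We obtain $F'$ by replacing the contribution of $\{\zeta>\tau_V\}$ by its probability $e^{-\sqrt V}$. With overwhelming probability,
$$
|\phi|\le(1-c|\xi|^2)\beta+C\sqrt\varepsilon\qquad\text{on }B(0,\Lambda).
$$
This ball contains $X_S$ under $P_0$, so $\beta\le(1-c|\xi|^2)\beta+C\sqrt\varepsilon$. Therefore
$$
|E_0[e^{i\xi\cdot X_\zeta}]|\le\beta+\varepsilon\le C\sqrt\varepsilon\,|\xi|^{-2}.
$$
Integrating against the centered Gaussian law with covariance $\ell^{-2}\mathrm{Id}$ gives
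$$
P_0[|X_\zeta|\le\ell]\le CE_0\big[e^{-|X_\zeta|^2/2\ell^2}\big]\le C\sqrt\varepsilon\,\ell^2+Ce^{-c\ell^2/r^2}\le C\ell^{-2},
$$
and (5.5) follows.

The distance required by $(H_{n'})$ is $(n')^{480A/d}$. It is at most $\ell$ when $n'\le V^A$, because $d\ge1200\cdot480A^2$. So $(H_{n'})$ holds for $V\le n'\le V^A$, and by induction for all $n'\ge V$. □

5.3. *Steps of length $L$.* Let $\zeta_L^x$ be the first time at which $X[0,t]^1$ contains a point of a Poisson process with intensity $\exp((|y-x|-L)/\sqrt L)\,dy$. Integrating this intensity shows that, for any trajectory started in $B(x,L/2)$,
$$
\zeta_L^x\text{ lies between the exit times from }B(x,L-L^{3/4})\text{ and }B(x,L+L^{3/4}), \tag{5.6}
$$
except with $\hat P$-probability $\exp(-L^{1/5})$. The intensities for two centers differ by a factor at most $\exp(|x-x'|/\sqrt L)$. By thinning a common Poisson process, we can therefore arrange that
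$$
\hat P[\zeta_L^x\ne\zeta_L^{x'}]\le2|x-x'|/\sqrt L. \tag{5.7}
$$
An *$L$-step* has duration $\zeta_L=\zeta_L^{X_0}\wedge T_{2L}$ and displacement $\Delta_L=X_{\zeta_L}-X_0$. Successive steps use independent Poisson processes.

PROPOSITION 5.3. *Assume $(H_n)$ and let $L=n^{15000}$. Let $\varphi(y,t)\in[0,1]$ be $C/L$-Lipschitz in $y$ and $L^{-2}$-Lipschitz in $t$. If $\varphi$ does not depend on $t$, then with overwhelming probability*
$$
\sup_{|x|\le1}\big|E_{x,\omega}[\varphi(\Delta_L,\zeta_L)]-E_0[\varphi(\Delta_L,\zeta_L)]\big|\le3L^{-1/300}. \tag{5.8}
$$
*For general $\varphi$, there is an overwhelming event on which (5.8) holds provided that $E_{x,\omega}[T_{\sqrt L}]\le L^{3/2}$ for all $|x|\le L$.*

PROOF. Take $\varepsilon=n^{-100}=L^{-1/150}$, so that $\Lambda/\sqrt L=\varepsilon^4$. Let $F=\hat E[\varphi(X_{\zeta_L^0},\zeta_L^0)]$, and obtain $F'$ by replacing $\varphi$ by 1 on $\{\zeta_L^0>\tau_V\}$.

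For $|X_0|\le2\Lambda$ and $R\le\tau_\Lambda\le T_{\sqrt L}$, we have $|F-F\circ\theta_R|\le\exp(-L^{1/5})+R/L^2$. The last term is absent if $\varphi$ does not depend on $t$. This gives (5.2).

By (5.7), $|F(Y+\Gamma)-F(\Gamma)|\le C\varepsilon^4$ for every admissible shift. Since $3L\le V^{1/1200}$, (5.5) and (5.6) give $E[(F'-F)(Y+\Gamma)]\le\varepsilon/2$. So Proposition 5.1 applies with $\bar h=E_0[F]+\varepsilon$. It also applies to $1-\varphi$. Finally, by (5.6) and (5.7), $F$ and $\hat E[\varphi(\Delta_L,\zeta_L)]$ differ by at most $\varepsilon$ when $|X_0|\le1$. □

**6. The invariance principle.** In Sections 6.1 and 6.2 we assume that $(H_n)$ holds for one large $n$. By Proposition 5.2 it then holds for all large $n$. An event depending on $L$ has *high probability* if its complement has probability $O(L^{-k})$ for every $k$.

Set $\gamma=10^{-5}$. A point $x$ is *$L$-good* if, for all unit vectors $e$,
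$$
|E_{x,\omega}[\Delta_L]|\le L^{1-\gamma},\quad \Big|E_{x,\omega}[\Delta_L\Delta_L^{\mathsf T}]-\frac{L^2}{d}\mathrm{Id}\Big|\le L^{2-\gamma},\quad P_{x,\omega}\Big[|\Delta_L-Le|\le\frac L{10}\Big]\ge c_0. \tag{6.1}
$$
This depends only on the environment in $B(x,2L)$. Under $P_0$ the law of $\Delta_L$ is rotation invariant, and its length is controlled by (5.6). Apply Proposition 5.3 to suitably truncated coordinates, to their products, and to finitely many bump functions. For a suitable $c_0(d)>0$ and all large $L$, we obtain
$$
\mathbb P[\text{all points of }B(0,1)\text{ are $L$-good}]\ge1-\exp(-L^\gamma). \tag{6.2}
$$

6.1. *The duration of a step.* We start from a crude bound, proved in Appendix A.2.

LEMMA 6.1. *With high probability, $E_{x,\omega}[T_L]\le L^C$ for all $|x|\le1$.*

Let $s_L(x)=L^{-2}E_{x,\omega}[\zeta_L]$.

LEMMA 6.2. *Let $L$ be large and $L^{1+\gamma/4}\le M\le L^{1+\gamma/2}$. Suppose that all points of $B(x,3M)$ are $L$-good, and that $s^-\le s_L\le s^+$ on this ball. Then both $s_M(x)$ and $M^{-2}E_{x,\omega}[T_M]$ lie between $(1-L^{-\gamma/5})s^-$ and $(1+L^{-\gamma/5})s^+$.*

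PROOF. Let $Z_k$ be the position after $k$ steps from $x$. As long as $Z_k\in B(x,2M)$, (6.1) shows that the conditional mean increment of $|Z_k-x|^2$ is $L^2(1+O(L^{-\gamma/2}))$. Let $M/3\le M'\le2M$. By optional stopping, the mean number of steps needed to reach distance $M'$ is $(M'/L)^2(1+O(L^{-\gamma/4}))$.

Each step stays within distance $2L$ of its starting point. So $T_{M'}$ lies between the total durations of the steps needed to reach the distances $M'-3L$ and $M'$. For $M/2\le M'\le2M$, this gives
$$
(1-CL^{-\gamma/4})s^-\le(M')^{-2}E_{x,\omega}[T_{M'}]\le(1+CL^{-\gamma/4})s^+.
$$
The bound on $s_M(x)$ follows from (5.6) and $\zeta_M\le T_{2M}$. □

PROPOSITION 6.3. *There is a constant $s_\infty\in(0,\infty)$ such that, for all $\beta,\eta>0$, with high probability,*
$$
|s_L(x)-s_\infty|\le\eta\quad\text{and}\quad E_{x,\omega}[T_{4L}]\le L^{2+\beta}\qquad\text{for all }|x|\le L^2. \tag{6.3}
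$$

PROOF. Let $\ell=L^{(1+\gamma/2)^{-j}}$ for a fixed $j$. By Lemma 6.1 and a union bound, with high probability $c\ell^{-2}\le s_\ell\le\ell^C$ on $B(0,L^3)$. Apply Lemma 6.2 $j$ times, using (6.2). As $j$ is arbitrary, we find that for every $\beta>0$, with high probability,
$$
s_L(x)\ge L^{-\beta}\quad\text{and}\quad E_{x,\omega}[T_L]\le L^{2+\beta}\qquad\text{for all }|x|\le L^2. \tag{6.4}
$$
This gives the second claim. It also shows that the proviso in Proposition 5.3 holds with high probability.

Take $\beta=10^{-4}$ and $\varphi(y,t)=(tL^{-2-2\beta})\wedge1$. By the second claim and the Markov property, with high probability $P_{x,\omega}[\zeta_L>kL^{2+2\beta}]\le\exp(-ckL^\beta)$ for all $k\ge1$ and $|x|\le1$. The truncation in $\varphi$ is therefore negligible. With the deterministic number $\bar s_L=L^{2\beta}E_0[\varphi(\Delta_L,\zeta_L)]$, (5.8) gives $|s_L(x)-\bar s_L|\le4L^{2\beta-1/300}$. By (6.4) and a union bound, with high probability,
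$$
|s_L(x)/\bar s_L-1|\le L^{-\gamma}\qquad\text{for all }|x|\le L^2. \tag{6.5}
$$
Lemma 6.2 now implies that $\bar s_M/\bar s_L=1+O(L^{-\gamma/5})$ for $L^{1+\gamma/4}\le M\le L^{1+\gamma/2}$. Given $L$, every sufficiently large $M$ can be reached from $L$ by a chain of scales related in this way, and along the chain the errors sum to $O(L^{-\gamma/5})$. So $\log\bar s_L$ converges as $L\to\infty$, and (6.3) follows from (6.5). □

6.2. *Convergence and transience.*

PROPOSITION 6.4. *The alternative* (D) *holds, with $\sigma^2=1/(ds_\infty)$.*

PROOF. Take $\beta=\gamma/8$. By the Borel–Cantelli lemma, for a.e. $\omega$ and every $\eta>0$, for all large $L\in2^{\mathbb N}$, all points of $B(0,L^2)$ are $L$-good and (6.3) holds. Given a large $M$, choose such an $L$ with $L^{1+\gamma/4}\le M\le L^{1+\gamma/3}$. Start the diffusion at any $|x|\le M$ and consider its first $t(M/L)^2$ steps, for a fixed $t$. They all take place in $B(0,L^2/2)$.

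By (6.1), the conditional means of the displacements add up to at most $t(M/L)^2L^{1-\gamma}=o(M)$. Their conditional covariances add up to $(t/d+o(1))M^2\mathrm{Id}$. During each step the diffusion moves by at most $2L=o(M)$. The martingale invariance principle shows that the rescaled chain converges to a Brownian motion with variance $1/d$.

The conditional means of the durations add up to $(ts_\infty+o(1))M^2$. By (6.3) and the Markov property, their conditional second moments are at most $CL^{4+2\beta}$, and $(M/L)^2L^{4+2\beta}=o(M^4)$. The total duration divided by $M^2$ thus converges to $ts_\infty$ in probability, locally uniformly in $t$. This proves the invariance principle, uniformly over starting points $|x|\le M$.

In particular, for all large $M$ and $|x|=M$, the probability of entering $B(0,M/2)$ before leaving $B(0,2M)$ is at most $1/3$, since the Brownian probability is at most $1/5$. Comparison of the successive dyadic radii with a biased random walk shows that $|X_t|\to\infty$ a.s. □

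6.3. *Proofs of the main results.*

PROOF OF THEOREMS 1.1 AND 1.2. Let $K=10^{11}\ge960A$. Assume (1.4) with $t_0$ large, and put $n=t^2$. Then $\rho^{12}\le t^{K/d}$. If $\mathcal V_t\ge n$, the trajectory makes at least $ct^2$ successive exits from unit balls before time $t$. Since $P_{x,\omega}[T_1>1]\ge c$, this has probability at most $e^{-t}$. So $P_0[T_{\rho^{12}}\le\tau_n]\ge1/t-e^{-t}\ge1/n$. This is $(H_n)$, and (D) follows from Proposition 6.4.

If (1.4) fails, the Borel–Cantelli lemma along dyadic times gives (S). Since $K/d<1/2$, the alternatives (D) and (S) exclude each other. Under (S) the invariance principle holds with $\sigma=0$. □

PROOF OF COROLLARY 1.3. If (D) holds, choose $t\ge t_0\vee2$ such that the open event $\{\sup_{s\le t}|X_s|>t^{K/d}\}$ has annealed probability larger than $1/2$. The map $\omega\mapsto P_{0,\omega}$ is weakly continuous ([23], Theorem 11.1.4). The same inequality therefore holds in a neighborhood of $\mathbb P$, and Theorem 1.2 applies there.

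For the second claim, fix a large $t\ge t_0$ and let $\ell=t^{K/d}$. If $\mathbb E|b(0)|$ is small enough, the Lipschitz bound in (1.1) shows that $|b|\le1/t$ on $B(0,\ell)$ with probability at least $1/2$. On this event, Itô's formula for $|X|^2$ gives $E_{0,\omega}[T_\ell]\le2\nu\ell^2/d\le t/2$. Hence $P_0[T_\ell\le t]\ge1/4$, which implies (1.4). □

## APPENDIX

**A.1. Proof of Lemma 4.1.** For compact $D$, let $q(D)=P_U[H_{D^3}\le S_m]$. This function is monotone and subadditive. Split $X[0,S_m]$ into its *near* part, inside $B(X_0,\rho)$, and its *far* part. The near part has size at most $2m$.

Since $X_0$ is independent of $\Gamma$ and has density at most $1/v$, the near part meets $D^3$ with probability at most $Cm\|D\|/v$. By (2.4), the far part does so with probability at most $CV^3\|D\|\rho^{1-d}$. In particular, $q(D)\le C\delta^6$ when $D$ is a unit ball.

Consider next two independent trajectories of law $P_U$. They come within distance 3 of each other only if their near parts do, or if the far part of one comes within distance 3 of the other. Hence
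$$
E_U[q(X[0,S_m])]\le C(m^2/v+V^6\rho^{1-d})\le C\delta^6.
$$
Let $S'=S_m\wedge\inf\{t:q(X[0,t])\ge\delta^{9/2}\}$. The two bounds above give
$$
q(X[0,S'])\le2\delta^{9/2},\qquad P_U[S'<S_m]\le C\delta^{3/2}. \tag{A.1}
$$

Now sample $l=\lceil\delta^{-3}\rceil$ trajectories with their marks, independently under $P_{U,\omega}$, in one environment. Let $\Psi_1,\dots,\Psi_l$ be the corresponding values of $\Psi$. Reveal the trajectories in turn, the $i$th one up to time $S'\wedge H_{D_{i-1}^3}$, where $D_{i-1}$ is the union of the ranges revealed before. Call $i$ *regular* if $S'=S_m<H_{D_{i-1}^3}$ for this trajectory. In that case $\Psi_i$ is revealed.

By Lemma 2.1, given what has been revealed before, the $i$th piece has the law of a $P_U$-trajectory stopped by the same rule. By (A.1), the conditional probability that $i$ is not regular is at most $2l\delta^{9/2}+C\delta^{3/2}\le C\delta^{3/2}$. The conditional mean of $\Psi_i1\{i\text{ regular}\}$ is therefore $E_U[\Psi]+O(\delta^{3/2})$.

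Apply Azuma's inequality to these variables and to the indicators of regularity. It shows that $l^{-1}\sum\Psi_i$ is within $\delta/2$ of $E_U[\Psi]$, except with probability $Ce^{-c\delta^2l}$. By Hoeffding's inequality given $\omega$, the same average is within $\delta/2$ of $E_{U,\omega}[\Psi]$, with the same bound on the exception. Since $\delta^2l\ge n$, the lemma follows. □

**A.2. Proof of Lemma 6.1.** We show that with high probability,
$$
P_{x,\omega}[\text{$X$ leaves $B(0,3L)$ before entering $B(0,1)$}]\ge L^{-C}\qquad\text{for all }|x|=2. \tag{A.2}
$$
This suffices. Indeed, cover $B(0,L+1)$ by $CL^d$ unit balls and apply (A.2) around each center. The mean time spent in each of these balls before leaving $B(0,L+1)$ is then at most $CL^C$.

Let $u=(\log L)^{1/4}$ and $\varrho_0=u^2$, and set $\varrho_{k+1}=\varrho_k+\ell_k$, where
$$
\ell_k=\varrho_k/u\ \text{ if }\varrho_k<(\log L)^{3/\gamma},\qquad \ell_k=\varrho_k/10\ \text{ otherwise.}
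$$
We stop when $\varrho_k\ge4L$. This takes at most $Cu\log\log L+C\log L\le C\log L$ stages. A unit vector $e$ is called *open* if, for each of these $k$, all points of $B(\varrho_ke,2\ell_k)$ are $\ell_k$-good.

Suppose that $e$ is open. From $|x|=2$, the diffusion reaches $B(\varrho_0e,1)$ without entering $B(0,1)$ with probability at least $e^{-Cu^2}$. From any $y\in B(\varrho_ke,\ell_k/2)$, write $\varrho_{k+1}e-y$ as a sum of two vectors of length $\ell_k$. By (6.1), with probability at least $c_0^2$, two $\ell_k$-steps bring the diffusion into $B(\varrho_{k+1}e,\ell_{k+1}/2)$. Meanwhile it stays in $B(\varrho_ke,5\ell_k)$, and so avoids $B(0,1)$. Multiplying these bounds gives (A.2).

It remains to find an open direction. By (6.2), with high probability all points of $B(0,10L)$ are $\ell_k$-good for every $k$ of the second kind. For $k$ of the first kind we have $\ell_k\ge u+k$. So, for a given $e$, the corresponding conditions hold with probability at least
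$$
1-\sum_kC\ell_k^d\exp(-\ell_k^\gamma)\ge\tfrac12.
$$
They involve only the environment outside $B(0,u^2/2)$, in the cone of angle $5/u$ around $e$. There are $cu^{d-1}\ge(\log L)^2$ directions for which these regions are at mutual distance at least 1. By (1.2), the conditions fail for all of them with probability at most $2^{-(\log L)^2}$. □
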